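\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Or}{{\mathcal O}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\st}{{\ast}}
\newcommand{\cc}{{\times}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\vol}{\operatorname{vol}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
The geometrization theorem for closed three-dimensional orbifolds, in the form proved by Kleiner and Lott, assumes orientability and the absence of bad suborbifolds. We remove both hypotheses. Once the shrinking soliton cylinders are added to Thurston's geometries, every closed $3$-orbifold has a geometric decomposition apart from summands in an explicit finite list. The list has $81$ members, of which $19$ are orientable, and none can be omitted. We also identify canonical aspherical summands and determine which closed $3$-orbifolds have positive scalar curvature.
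\end{abstract}

\title{Geometrization of Arbitrary Closed Three-Dimensional Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction} \label{sect1}

\subsection{Bad orbifolds and geometrization}
A closed orientable $3$-orbifold without bad $2$-dimensional suborbifolds has a geometric decomposition. For manifolds this is due to Perelman \cite{Perelman}. For orbifolds with nonempty singular locus it was announced by Thurston and proved by Boileau-Leeb-Porti \cite{BLP}; see also \cite{BMP,CHK}. Kleiner and Lott \cite[Theorem 1.1]{KL} obtained both cases at once from the Ricci flow.

Bad suborbifolds are excluded in \cite{KL} because the flow may form a neck modelled on $\R\times\Sigma$, with $\Sigma$ a Ricci soliton on a bad $2$-orbifold, and the surgery procedure has no cap for such a neck \cite[Subsection 7.9]{KL}. One may hope that geometrization holds for all closed $3$-orbifolds if the spaces $\R\times\Sigma$ are admitted as additional geometries. We show that this is false, but that it fails by only finitely many summands, and we find them all.

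Call a closed $3$-orbifold \emph{cylindrical} if it is an isometric quotient of some $\R\times\Sigma$. Say that it has \emph{Thurston type} if it is good and irreducible, and splits along $\pi_1$-injective Euclidean $2$-suborbifolds into quotients of the eight Thurston geometries. As in \cite{KL}, a \emph{$0$-surgery} is a connected sum or self-sum along a spherical $2$-orbifold.

\begin{theorem} \label{main}
Let $\Or$ be any closed $3$-orbifold. Then $\Or$ is obtained by $0$-surgeries from a finite disjoint union of closed connected orbifolds, each of which is
\begin{enumerate}
\item of Thurston type,
\item cylindrical, or
\item one of the $81$ sporadic orbifolds of Definition \ref{sporadic}.
\end{enumerate}
The statement becomes false if any sporadic orbifold is removed from the list.
\end{theorem}

If $\Or$ is orientable then so are its summands. There are $19$ orientable sporadic orbifolds. Each has underlying space $S^3$, and its singular locus is a planar graph with vertices $v_1,w_1,v_2,w_2$. There is an edge $v_1v_2$ labelled $q$, an edge $w_1w_2$ labelled $p$, and for $i=1,2$ a pair of edges $v_iw_i$ labelled $2$ and $b_i\ge 2$. The conditions are
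\begin{equation}
2\le p<q,\qquad \frac1q+\frac1{b_i}>\frac12,\qquad (b_1,b_2)\neq(2,2).
\end{equation}

The closest earlier result is the structure theorem of Lehman-Rieck \cite{LR}. They show that a closed \emph{orientable} $3$-orbifold can be made good by repeatedly cutting out pieces from twelve explicit families and capping the boundary. Theorem \ref{main} applies without orientability, reduces the nongeometric pieces to a finite list, and shows that this list is minimal. The good nonorientable case should not be regarded as new: once a finite manifold cover is available, it follows from work of Meeks-Scott \cite{MS} and Dinkelbach-Leeb \cite{DL}.

The next theorem says that the aspherical summands can be chosen canonically. A \emph{lowering} $\Or_m$ of $\Or$ is an orbifold with the same underlying space in which the labels $\ell(e)$ of the singular edges are replaced by integers $1\le m(e)\le\ell(e)$.

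\begin{theorem} \label{canonical}
Every closed $3$-orbifold $\Or$ has a good lowering $\Or^+=\Or_{\ell^+}$ such that $m\le\ell^+$ whenever $\Or_m$ is good. The presentation in Theorem \ref{main} can be chosen so that its summands of Thurston type are those of a geometric decomposition of $\Or^+$, together with finitely many spherical orbifolds.
\end{theorem}

In particular, the fundamental groups of the aspherical summands are the maximal one-ended subgroups of $\pi_1(\Or^+)$, so they depend only on $\Or$. The orbifold $\Or^+$ also governs scalar curvature. Write $\sigma(\Or)=\sup_g R_{\min}(g)\vol(g)^{2/3}$.

\begin{theorem} \label{scalar}
For a closed connected $3$-orbifold $\Or$, the following are equivalent.
\begin{enumerate}
\item $\Or$ has a metric of positive scalar curvature.
\item $\pi_1(\Or^+)$ is virtually free.
\item $\Or$ is obtained by $0$-surgeries from spherical, cylindrical and sporadic orbifolds.
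\end{enumerate}
If $\Or$ is orientable and these conditions fail then $\sigma(\Or)=-\frac32V^{2/3}$, where $V$ is the total volume of the hyperbolic pieces of $\Or^+$, normalized to have curvature $-\frac14$.
\end{theorem}

For results of this kind in the absence of bad suborbifolds, see \cite[Section 10]{KL} and \cite{Huang}.

\subsection{Discussion of the proof}
The geometrization of good orientable orbifolds is an input to our argument. We do not construct a Ricci flow through bad necks.

From \cite{LR} we take the idea of thickening the union of a bad suborbifold and the heavier of the edges that it meets. In the orientable case, the necklaces of Section \ref{sect3} include the pieces called Form~1 there, capped off. Instead of removing such neighborhoods one at a time, we choose all of the bad suborbifolds first, in order of their smaller labels. This produces $\Or^+$, and what is removed is an explicit union of blocks, one for each vertex involved.

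These blocks break into simple caps. Most caps are quotients of $\Sigma\times[-1,1]$, and the positivity of the Euler characteristic of a vertex link leaves only finitely many others. The nongeometric blocks bounded by teardrops or their mirror quotients can be traded for spherical orbifolds, with one exception. The remaining caps give $80$ bad orbifolds with no essential spherical suborbifold, and the exception gives the last sporadic orbifold.

\subsection{Organization of the paper}
Section \ref{sect2} fixes terminology. In Section \ref{sect3} we classify caps and define the sporadic orbifolds, and in Section \ref{sect4} we show that each of them is needed. Theorems \ref{main} and \ref{canonical} are proved in Section \ref{sect5}, and Theorem \ref{scalar} in Section \ref{sect6}. The appendix treats possibly nonorientable orbifolds without bad suborbifolds.

\section{Orbifold topology} \label{sect2}

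In this section we set up notation. General references are \cite{BMP,KL,Scott}. Orbifolds are smooth and effective. A closed orbifold is compact and has no orbifold boundary, but it may have mirrors.

\subsection{Edges, vertices and surfaces}
A singular point of a $3$-orbifold is a \emph{mirror point}, an \emph{edge point} or a \emph{vertex} according as its local group fixes a subspace of dimension $2$, $1$ or $0$. An \emph{edge} is a component of the set of edge points. It is a circle or an open arc whose ends tend to vertices. The normal disk of an edge $e$ is
\[
E_k=D^2//\Z_k\quad\text{(cone type)}\qquad\text{or}\qquad E_k=D^2//D_k\quad\text{(corner type)},
\]
where $k=\ell(e)\ge2$ is the \emph{label} and $D_k$ is dihedral of order $2k$. We use this notation for $k=1$ as well. For a given type, the boundary $\D E$ of $E_k$ does not depend on $k$.

We use Conway's symbols for $2$-orbifolds. Thus $\st$ denotes a mirror boundary and $\cc$ a crosscap, while the numbers before and after $\st$ are the labels of cone points and corner points. The links of vertices are
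\begin{equation} \label{links}
abc,\quad \st abc,\quad n\cc,\quad n\st,\quad 2\st n,\quad 3\st2 .
\end{equation}
Here $\frac1a+\frac1b+\frac1c>1$, and all labels are at least $2$, except that $n=1$ is allowed in $n\cc$. The other spherical $2$-orbifolds are $nn$ and $\st nn$, with $n\ge1$. The closed bad $2$-orbifolds are the unions $\Sigma=E_p\cup_{\D E}E_q$ with $1\le p<q$. We say that $\Sigma$ has \emph{labels} $(p,q)$. A closed connected $2$-orbifold with $\chi>0$ is spherical or bad.

A \emph{surface} in a $3$-orbifold is a closed connected $2$-suborbifold $S$ with a neighborhood $S\times(-1,1)$. It contains no vertex. A good orbifold contains no bad surface. A $3$-orbifold is \emph{irreducible} if every spherical surface bounds a discal suborbifold; unlike \cite{KL}, we do not include the absence of bad surfaces in this definition. We write $C(L)$ for the discal orbifold with spherical boundary $L$.

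A $0$-surgery removes the interiors of two disjoint discal suborbifolds and identifies their boundaries. It is undone by cutting along a spherical surface and coning off the two copies. Any diffeomorphism of spherical $2$-orbifolds is isotopic to an isometry \cite[Section 2.2]{DL}, so coning off is well defined. A $0$-surgery on a good orbifold gives a good orbifold, because the local groups still inject into the fundamental group, by van Kampen's theorem.

The following two facts are proved in the appendix.

\begin{lemma} \label{irred}
If a finite group $G$ acts effectively on a compact connected orientable irreducible $3$-manifold $M$ then $M//G$ is irreducible.
\end{lemma}

\begin{proposition} \label{good}
A closed $3$-orbifold with no bad surface is finitely covered by a manifold. It is obtained by $0$-surgeries from orbifolds of Thurston type, each of the form $M//G$ with $M$ a closed orientable irreducible manifold and $G$ finite.
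\end{proposition}

\subsection{Bad $2$-orbifolds}
A bad $2$-orbifold of cone type has a Ricci soliton metric, which is positively curved and $O(2)$-invariant \cite{Wu}. One of corner type is the quotient of such a soliton by a reflection. We always use these metrics. A closed connected $3$-orbifold is \emph{cylindrical} if it is $(\R\times\Sigma)//\Gamma$ with $\Sigma$ bad and $\Gamma\subset\Isom(\R)\times\Isom(\Sigma)$ discrete. Each of its local groups preserves a line.

In both types, $\Sigma$ has an isometric involution $\rho$ which preserves $E_p$ and $E_q$ and reverses the orientation of the underlying sphere or disk.

\begin{lemma} \label{mcg}
Every self-diffeomorphism of $\Sigma$ is isotopic to $\id$ or $\rho$.
\end{lemma}
\begin{proof}
Composing with $\rho$, assume that it preserves orientation. It fixes each cone or corner point, since $p\ne q$. The claim now follows from the triviality of the pure mapping class group of a sphere with at most two marked points, and of the mapping class group of a disk relative to its boundary. The passage to orbifold isotopies is as in \cite[Section 2.2]{DL}.
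\end{proof}

\subsection{Lowering labels}
To \emph{lower} a cone or corner point of a $2$-orbifold from $q$ to $p<q$ is to replace its neighborhood $E_q$ by $E_p$. This increases $\chi$.

Let $\Or$ be a closed $3$-orbifold and let $m$ be an integer-valued function on its edges with $1\le m\le\ell$. Remove discal neighborhoods of the vertices. Each edge $e$ now has a tubular neighborhood which is an $E_{\ell(e)}$-bundle with orthogonal transition maps. Replace it by the $E_{m(e)}$-bundle with the same transition maps. If all of the resulting boundary components are spherical, we cone them off and obtain the \emph{lowering} $\Or_m$.

\section{Caps and necklaces} \label{sect3}

In this section we describe the bad summands that will occur.

\subsection{Caps}
Let $L$ and $L'$ be spherical $2$-orbifolds, with $L'$ obtained from $L$ by lowering a set $I$ of points. Let $P$ be the common complement of disk neighborhoods of these points. Put
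\begin{equation}
H(L,L')=C(L)\cup_{P\times\{0\}}(P\times[0,1])\cup_{P\times\{1\}}C(L').
\end{equation}
For each point of $I$, lowered from $q$ to $p$, this orbifold has a bad boundary component $E_q\cup(\D E\times[0,1])\cup E_p$.

\begin{lemma} \label{compose}
Suppose that $L''$ is spherical and is obtained from $L'$ by lowering a set of points $J$ disjoint from $I$. Then $H(L,L'')$ is obtained by a $0$-surgery from $H(L,L')\sqcup H(L',L'')$.
\end{lemma}
\begin{proof}
Perform the $0$-surgery at the centers of the two copies of $C(L')$. The result consists of $C(L)$ and $C(L'')$, joined by a cylinder over the underlying surface of $L$. For each $x\in I\cup J$ the cylinder has a hole on the vertical line through $x$, and the label of that line changes across the hole. The holes for $I$ lie below those for $J$. Sliding them along their lines to a common height gives $H(L,L'')$.
\end{proof}

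We call $H(L,L')$ a \emph{cap} if $L$ is a vertex link and $I$ is a single point. Its type and labels $(p,q)$ are those of its boundary. Inspection of (\ref{links}) shows that the caps are the following, where we list $L$ and lower a point of the given type with label $q$.
\begin{equation} \label{table}
\begin{array}{l|l|l}
(p,q)&\text{cone type}&\text{corner type}\\ \hline
\text{any } 1\le p<q&22q,\ q\cc,\ q\st&\st22q,\ 2\st q\\ \hline
(2,3)&233,\ 234,\ 235,\ 3\st2&\st233,\ \st234,\ \st235\\
2\le p<q,\ q\in\{4,5\}&23q&\st23q\\
(1,2)&233&\st233,\ 3\st2
\end{array}
\end{equation}
Indeed, for $p\ge2$ the lowered link is always spherical, so one only has to list the points of label $q\ge3$ in (\ref{links}). For $p=1$, lowering a point of $abc$ or $\st abc$ gives a spherical orbifold exactly when the other two labels agree, and lowering the cone point of $2\st n$ or $3\st 2$ gives a bad one.

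The caps in the first row have $\chi(P)=0$, and we call them \emph{flat}. The others are \emph{exceptional}. For an exceptional cap, the group of $L$ contains the tetrahedral rotation group and so preserves no line.

\begin{lemma} \label{flat}
Each flat cap is diffeomorphic to $(\Sigma\times[-1,1])//\langle(\tau,-1)\rangle$ for an isometry $\tau$ of $\Sigma$ with $\tau^2=\id$.
\end{lemma}
\begin{proof}
Such a quotient is the union of the two discal orbifolds $(E_k\times[-1,1])//\Z_2$, $k=p,q$, along $(\D E\times[-1,1])//\Z_2$. In the cone type, the choices $\tau=\rho$, the rotation by $\pi$, and $\id$ give $L=22q$, $q\cc$ and $q\st$. In the corner type, $\tau=\id$ and $\rho$ give $L=\st22q$ and $2\st q$.
\end{proof}

\subsection{Necklaces}
A \emph{necklace} is a union of two caps along their boundaries.

\begin{lemma} \label{cyl}
A necklace with two flat caps is cylindrical. So is a $\Sigma$-bundle over $S^1$, for $\Sigma$ bad.
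\end{lemma}
\begin{proof}
By Lemma \ref{mcg}, the gluing map or monodromy may be taken to be an isometry. The product metrics then fit together, using Lemma \ref{flat} in the first case. We obtain a quotient of $\R\times\Sigma$ by an infinite dihedral or infinite cyclic group.
\end{proof}

\begin{definition} \label{sporadic}
The \emph{sporadic orbifolds} are the necklaces with $p\ge2$ that have at least one exceptional cap, together with the necklace
\[
N_0=H(\st233,\st33)\cup H(\st222,\st22).
\]
\end{definition}

The underlying space of $N_0$ is a $3$-ball with mirror boundary. Its edges are two disjoint loops on the boundary sphere, labelled $3$ and $2$, and an arc labelled $2$ that joins them.

By Lemma \ref{mcg}, two given caps can be glued in at most two ways, and in just one way if $\rho$ extends over either cap. It does extend whenever $P$ has a self-diffeomorphism reversing $\D P$. This holds for all flat caps, and for all caps of cone type, where $|P|$ is a disk, an annulus or a M\"obius band. Thus for $p\ge2$ the second gluing has to be counted only for two exceptional caps of corner type. From (\ref{table}) we obtain the following numbers of necklaces with an exceptional cap.
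\begin{equation} \label{count}
\begin{array}{l|c|c|c}
(p,q)&\text{cone type}&\text{corner type}&\text{orientable}\\ \hline
(2,3)&10+4\cdot3=22&2\cdot6+3\cdot2=18&6+3=9\\
\text{each of the other five}&1+3=4&2+2=4&1+1=2\\ \hline
\text{total}&42&38&19
\end{array}
\end{equation}
The last column counts those necklaces of cone type for which both links have the form $abc$. Including $N_0$, the total is $81$. We show next that there are no repetitions.

\section{Minimality of the sporadic list} \label{sect4}

In this section we prove the last assertion of Theorem \ref{main}.

\subsection{Necklaces with $p\ge2$}
Let $A=H(L_1,L_1')\cup H(L_2,L_2')$ be a necklace with $p\ge2$. Let $v_i$ and $w_i$ be the centers of $C(L_i)$ and $C(L_i')$. There is an edge $e$ from $v_1$ to $v_2$ with label $q$, and an edge $f$ from $w_1$ to $w_2$ with label $p$. Each interior point of $P_i$ determines a \emph{vertical arc} from $v_i$ to $w_i$, whose interior lies in a single stratum. All edges other than $e$ and $f$ are vertical arcs.

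\begin{lemma} \label{handle}
The orbifolds $A-\overline e$ and $A-\overline f$ are good and irreducible.
\end{lemma}
\begin{proof}
The second is the interior of $W=C(L_1)\cup_{E_q}C(L_2)$. The group $\pi_1(W)$ is an amalgam of two finite groups, so it has a free normal subgroup of finite index, which we may take to preserve orientation. The corresponding cover is made of balls glued along disks, so it is a handlebody. Now apply Lemma \ref{irred}. The argument for $A-\overline e$ is the same.
\end{proof}

\begin{proposition} \label{neckirred}
The necklace $A$ is irreducible.
\end{proposition}
\begin{proof}
By Lemma \ref{handle}, it suffices to show that no spherical surface $S$ meets both $e$ and $f$. Such an $S$ would have two cone points, or two corner points, with different labels. Hence $S=abc$ in the cone type and $S=\st abc$ in the corner type. In both cases $S$ meets the edges in exactly three points.

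The group $\pi_1(A)$ is a quotient of $\pi_1(A-\overline f)$, so it is generated by elements of finite order. It therefore does not surject onto $\Z$, and $S$ separates $A$. We claim that $v_i$ and $w_i$ lie on the same side of $S$.
\begin{itemize}
\item If $L_i$ has the form $abc$ or $\st abc$ then two edges join $v_i$ to $w_i$. Since $S$ meets the edges other than $e$ and $f$ at most once in total, it misses one of the two.
\item If $L_i$ is $q\st$ or $3\st2$ then $A$ has cone type, so $S$ misses all mirrors. Some vertical arc lies in a mirror.
\item If $L_i=2\st q$ then $A$ has corner type, so $S$ has no cone points. Some vertical arc is an edge of cone type.
\item If $L_i=q\cc$ then $P_i$ is a M\"obius band. The vertical arcs through its core sweep out an open annulus, which we may assume transverse to $S$. If $S$ separated $v_i$ from $w_i$, it would contain an essential circle of this annulus. That circle reverses the orientation of $A$, whereas $S=abc$ has an orientable neighborhood.
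\end{itemize}
This proves the claim. It follows that $S$ meets each vertical edge an even number of times, and meets $e$ and $f$ with the same parity. So the total number of intersections is even, a contradiction.
\end{proof}

\begin{lemma} \label{distinct}
The $81$ sporadic orbifolds are pairwise nondiffeomorphic. None is cylindrical or of Thurston type.
\end{lemma}
\begin{proof}
Each contains a bad surface and has a local group that preserves no line. This gives the second statement. Only $N_0$ has an edge whose two ends are at the same vertex.

For the others, Lemma \ref{handle} shows that every bad surface meets both $e$ and $f$. So the diffeomorphism type determines these two edges, their type and their labels. The links of the endpoints of $e$ then determine the caps. Finally, consider two exceptional caps of corner type, whose vertical edges have labels $2,b_1$ and $2,b_2$ with $b_i\ge3$. The two gluings are distinguished by whether the two vertical edges labelled $2$ lie on the same mirror adjacent to $e$.
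\end{proof}

\subsection{Sporadic summands persist}

\begin{proposition} \label{minimal}
If a sporadic orbifold $A$ is presented as in Theorem \ref{main} then $A$ is one of the summands.
\end{proposition}
\begin{proof}
If $A$ is irreducible then undoing a $0$-surgery in $A$ leaves a copy of $A$ as a component. By Proposition \ref{neckirred} and induction on the number of $0$-surgeries, only $A=N_0$ remains.

Consider the following property of a closed orbifold $B$:
\begin{quote}
$|B|$ is a $3$-ball, its singular locus is the boundary sphere, and some edge $\lambda$ with label $3$ has both ends at the same vertex $v$.
\end{quote}
It holds for $N_0$. We claim that if $B$ has this property and we cut along a spherical surface $S$ and cone off, then one of the components has it.

The surface $S$ has no cone points, and $\R P^2$ does not embed in a ball. If $S$ is a smooth sphere, it bounds a smooth ball and the claim is clear. Otherwise $|S|$ is a properly embedded disk whose boundary meets the edges at most three times. Both new components are then balls whose singular locus is the boundary. The curve $\D|S|$ meets $\lambda$ zero times or twice. If it misses $\lambda$, the loop survives. If it meets $\lambda$ twice and meets no other edge, the part of $\overline\lambda$ containing $v$ closes up to a loop at $v$. If it also meets a third edge, the part not containing $v$ closes up to a loop at a new vertex. This proves the claim.

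Hence some summand $B$ of $N_0$ has the property. The link of $v$ must be $\st233$, so $B$ is not cylindrical. Push $\overline\lambda$ off itself in $\D|B|$, to the side of the third edge at $v$. The resulting curve meets the edges exactly once and spans a bad surface $\st2$. So $B$ is not of Thurston type. Thus $B$ is sporadic, and since it has a loop, $B=N_0$.
\end{proof}

\section{Decomposition and proof of Theorems \ref{main} and \ref{canonical}} \label{sect5}

In this section we first break the blocks $H(L,L')$ into caps. We then cut an arbitrary closed orbifold into such blocks and a good part.

\subsection{Blocks with a label lowered to one}

\begin{lemma} \label{trade}
Each of the orbifolds
\[
H(3\st2,3\st),\quad H(\st233,\st33),\quad H(\st2bc,\st),\quad H(233,33),\quad H(2bc,S^2)
\]
is obtained by $0$-surgeries from a disjoint union of flat caps and one closed orbifold, which is spherical or is $N_0$.
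\end{lemma}
\begin{proof}
The first three have a $3$-ball as underlying space. We describe such an orbifold by the labelled graph of corner edges on the boundary sphere, together with any interior edge. A boundary component $\st n$ is recorded by shrinking it to a point, a \emph{free end} of an edge labelled $n$.

The graph of the flat cap $H(\st22n,\st22)$ is a loop labelled $2$ at a vertex $u'$, with an edge labelled $n$ from $u'$ to a free end. Let $u$ be a vertex with link $\st22n$ in another orbifold, and let $z$ be an edge germ at $u$ with label $n$. Perform the $0$-surgery at $u$ and $u'$ that matches $z$ with the nonloop edge at $u'$. The vertex $u$ disappears, the other two germs at $u$ are joined to each other, and $z$ acquires a free end. We call this operation \emph{detaching} $z$.

\emph{(a)} In $N_0$, detach one end of the loop labelled $2$. What remains is the loop labelled $3$, with an embedded arc labelled $2$ from its vertex to a free end. This is $H(\st233,\st33)$.

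\emph{(b)} Let $G\subset O(3)$ be the reflection group with quotient $\st2bc$. Let $\Delta=S^3//(G\times\Z_2)$, where $\Z_2$ reflects the fourth coordinate. This is a tetrahedron with mirror faces. Its three legs have labels $2,b,c$ and its three base edges have label $2$. Detach the legs labelled $b$ and $c$ at their feet. The base is now a loop at the foot of the third leg, a vertex with link $\st222$. Detach one end of this loop. The remaining graph is a tripod with three free ends and labels $2,b,c$. This is $H(\st2bc,\st)$.

\emph{(c)} Take $b=c=2$, and let $\Z_3$ rotate $\Delta$ about the axis through its apex. The spherical orbifold $\Delta//\Z_3$ has an unknotted interior edge labelled $3$, from a vertex $v$ with link $3\st2$ to a vertex $w$ with link $3\st$. On the boundary there is an edge from $v$ to a vertex $u$ with link $\st222$, and a loop at $u$ around $w$. Detach one end of the loop. The boundary graph becomes an embedded arc labelled $2$ from $v$ to a free end, which misses $w$. It can be shortened along itself by an isotopy that preserves the interior edge. The result is $H(3\st2,3\st)$.

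The orientation double covers of the presentations in (c) and (b) are presentations of $H(233,33)$ and $H(2bc,S^2)$. Their closed summands are spherical, and their caps are the flat caps $H(22n,22)$.
\end{proof}

\begin{proposition} \label{blocks}
Let $L$ be a vertex link and let $L'$ be a spherical orbifold obtained from $L$ by lowering at least one point. Then $H(L,L')$ is obtained by $0$-surgeries from a disjoint union of caps, closed spherical orbifolds and copies of $N_0$, in which every cap with $p=1$ is flat.
\end{proposition}
\begin{proof}
First lower, one at a time, the points whose new label is at least $2$. Each intermediate orbifold is again on the list (\ref{links}). By Lemma \ref{compose}, this splits off caps with $p\ge2$. So we may assume that all new labels are $1$.

If just one point is lowered then we have a cap. It is flat, or else it is one of the three caps in the last row of (\ref{table}), to which Lemma \ref{trade} applies. Suppose that more than one point is lowered. If $L=k\st n$, lower the corner point first. The intermediate orbifold $k\st$ is a vertex link, so Lemma \ref{compose} reduces us to the previous case. Otherwise $L$ is $2bc$ or $\st2bc$. Lowering exactly two of its points to $1$ would give a bad orbifold. So all three are lowered, and Lemma \ref{trade} applies again.
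\end{proof}

\subsection{A system of bad surfaces}
Let $\Or$ be a closed $3$-orbifold. We inductively choose bad surfaces $\Sigma_k$, with labels $(p_k,q_k)$, and edges $e_k$. Among the bad surfaces disjoint from
\[
\Sigma_1\cup e_1\cup\dots\cup\Sigma_{k-1}\cup e_{k-1},
\]
let $\Sigma_k$ be one for which $p_k$ is least. Let $e_k$ be the edge through its point of label $q_k$. If $p_k>1$, let $f_k$ be the edge through its point of label $p_k$. The edges $e_k$ are distinct, so the process stops after some number $n\ge0$ of steps.

\begin{lemma} \label{disjoint}
The edge $e_k$ meets $\Sigma_k$ once and misses $\Sigma_j$ for $j\ne k$.
\end{lemma}
\begin{proof}
The first assertion holds because $p_k\ne q_k$. For $j>k$ the second holds by construction. If $j<k$ then $\Sigma_k$ was a candidate at step $j$, so $p_j\le p_k<q_k$. Thus $e_k\ne f_j$. Also $e_k\ne e_j$, and $\Sigma_j$ meets no edges other than $e_j$ and $f_j$.
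\end{proof}

Let $X$ be a regular neighborhood of $\bigcup_k(\Sigma_k\cup\overline{e_k})$. By Lemma \ref{disjoint}, it is the union of disjoint collars $\Sigma_k\times[-1,1]$ and the following pieces, attached along the disks $E_{q_k}\times\{\pm1\}$.
\begin{itemize}
\item For each $e_k$ that is a circle, there is a handle $E_{q_k}\times[0,1]$.
\item For each vertex $v$ that is an endpoint of some $e_k$, there is a discal orbifold $C(L_v)$, where $L_v$ is the link of $v$. It is attached along one disk for each end of an edge $e_k$ at $v$.
\end{itemize}
A piece of the first kind contributes a component $E_{p_k}\cup(\D E\times[0,1])\cup E_{p_k}$ to $\D X$. A piece of the second kind contributes a component $L_v^+$, obtained from $L_v$ by lowering each point on an edge $e_k$ from $q_k$ to $p_k$. All of these surfaces have $\chi>0$. None is bad, since the process has stopped. So they are spherical.

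Let $\widehat X$ and $Y$ be the closed orbifolds obtained by coning off the boundaries of $X$ and $\Or-\Int X$. Then $\Or$ is obtained by $0$-surgeries from $\widehat X\sqcup Y$.

\begin{lemma} \label{Y}
The orbifold $Y$ contains no bad surface.
\end{lemma}
\begin{proof}
A surface in $Y$ can be pushed off the centers of the cones, using its product neighborhood, and then radially out of the cones. If it were bad, the process would not have stopped.
\end{proof}

\begin{lemma} \label{X}
The orbifold $\widehat X$ is obtained by $0$-surgeries from spherical, cylindrical and sporadic orbifolds.
\end{lemma}
\begin{proof}
Suppose that $e_k$ is a circle. The cone on the corresponding boundary component is $E_{p_k}\times[0,1]$. Together with the handle it forms $\Sigma_k\times[0,1]$. So this component of $\widehat X$ is a $\Sigma_k$-bundle over $S^1$, which is cylindrical by Lemma \ref{cyl}.

The rest of $\widehat X$ is the union of the blocks $H(L_v,L_v^+)$, whose boundary components are joined in pairs by the collars. Apply Proposition \ref{blocks} to each block. Each boundary component then belongs to its own cap, so the collars join the caps into necklaces. A necklace with two flat caps is cylindrical. Any other one has $p\ge2$ and is sporadic.
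\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Spherical orbifolds have Thurston type, by Lemma \ref{irred}. The decomposition therefore follows from Lemmas \ref{Y} and \ref{X} and Proposition \ref{good}. The number of sporadic orbifolds and the minimality of the list are given by (\ref{count}), Lemma \ref{distinct} and Proposition \ref{minimal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canonical}]
Put $\ell^+(e_k)=p_k$, and $\ell^+=\ell$ on the other edges. The lowering $\Or^+$ is defined because the links $L_v^+$ are spherical. By Lemma \ref{disjoint}, no $f_k$ is lowered, so $\Sigma_k$ becomes the spherical surface $E_{p_k}\cup E_{p_k}$ in $\Or^+$.

Cut $\Or^+$ along these surfaces and cone off. Each of the pieces $C(L_v^+)$ and $E_{p_k}\times[0,1]$ has discal orbifolds attached to it along disks $E_{p_k}$, and so remains discal. The result is therefore $Y$. Thus $\Or^+$ is obtained from $Y$ by $0$-surgeries. In particular it is good, and a geometric decomposition of $Y$ is also one of $\Or^+$. The only further summands of Thurston type used for $\Or$ are the spherical ones in Lemma \ref{X}.

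Finally, suppose that $\Or_m$ is good. Then $\Sigma_k$ is not bad in $\Or_m$. Hence $m(e_k)=1$ if $p_k=1$, and $m(e_k)=m(f_k)\le p_k$ otherwise. So $m\le\ell^+$.
\end{proof}

\section{Scalar curvature and proof of Theorem \ref{scalar}} \label{sect6}

In this section we show that lowering labels preserves lower bounds on scalar curvature. Rounding off an edge of small cone angle is a familiar device; compare \cite{LM}. The cutoff in Step 2 below is a simple instance of the local flexibility in \cite{BH}.

We use the construction of Gromov-Lawson \cite{GL} at a point, with the volume control of \cite{PY}. Let $\kappa\le0$. It changes a metric with $R>\kappa$ inside a small punctured ball, so as to create an end isometric to $S^2(\delta)\times[0,\infty)$. The bound $R>\kappa$ is preserved, and both $\delta$ and the volume added before the start of the cylinder can be made arbitrarily small. The construction commutes with isometries fixing the point, so it applies to orbifolds. In particular, $0$-surgeries preserve the bound $R>\kappa$ at an arbitrarily small cost in volume; see also \cite[Section 10]{KL}.

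\begin{lemma} \label{lower}
Let $g$ be a metric on a closed $3$-orbifold $\Or$ with $R>\kappa$, where $\kappa\le0$. For every $\eps>0$, any lowering $\Or_m$ has a metric with $R>\kappa$ and volume less than $\vol(g)+\eps$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Replace a punctured neighborhood of each vertex $v$ by a cylindrical end $L_v\times[0,\infty)$, where $L_v$ has curvature $\delta^{-2}$. We still call the metric $g$.

\emph{Step 2.} Each edge is a geodesic. Work in Fermi coordinates around it, defined by a parallel normal frame in a local model, and let $r$ be the distance to the edge. In these coordinates let $g_0$ be the product metric of $S^2(\delta)\times\R$. It is invariant under orthogonal changes of frame, so it is defined along the whole edge. On the ends, $g_0=g$. Elsewhere $g_0-g=O(r^2)$, with first derivatives $O(r)$.

Given $\eta>0$, there is a cutoff $\phi(r)$ with values in $[0,1]$, equal to $1$ near $0$ and with arbitrarily small support, such that $|r\phi'|\le\eta$ and $|r^2\phi''|\le\eta$. Scalar curvature is linear in the second derivatives of the metric. Hence
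\begin{equation}
R\big(g+\phi(g_0-g)\big)=(1-\phi)R(g)+\phi R(g_0)+O(\eta)+O(r).
\end{equation}
This exceeds $\kappa$ for small $\eta$ and small support. So we may assume that $g=g_0$ in a tube of constant radius around the edges.

\emph{Step 3.} Suppose that an edge is lowered from $q$ to $p$. The metric on its normal disks is $dr^2+F(r)^2d\theta^2$ with $F=\frac\delta q\sin\frac r\delta$. Here $\theta\in\R/2\pi\Z$ in the cone type and $\theta\in[0,\pi]$ in the corner type. For small $r_0>0$, the graph of $F_1=\frac\delta p\sin\frac{r-r_0}\delta$ crosses that of $F$ from below, inside the tube. Use $F_1$ from $r_0$ to the crossing, and $F$ afterwards. The corner is concave, so it can be smoothed while keeping the Gauss curvature at least $\frac12\delta^{-2}$. This gives a rotationally symmetric metric on $E_p$, which we use in every normal disk. The new tube has $R>0$.

\emph{Step 4.} Each end is now a product $(L,h)\times[0,\infty)$, where $L$ is a spherical orbifold and $h$ has curvature $K_h\ge\frac12\delta^{-2}$ and area $O(\delta^2)$. The metric $dt^2+\psi(t)^2h$ has scalar curvature
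\[
\psi^{-2}\big(2K_h-2(\psi')^2-4\psi\psi''\big).
\]
So for any $\mu\in(0,1)$ we can pass from $\psi\equiv1$ to $\psi\equiv\mu$ with $R>0$, over a length $O(\delta)$ and with volume $O(\delta^3)$, uniformly in $\mu$.

By uniformization, $h=e^{2u}h_0$ with $h_0$ of constant curvature $1$. The metrics $e^{2su}h_0$, $s\in[0,1]$, all have positive curvature, since $1-s\Delta_{h_0}u$ is affine in $s$. Running slowly through this path and closing off with a rotationally symmetric cap gives a metric on $C(L)$ with $R>0$, which is the product of $h$ with an interval near the boundary. Scale it by $\mu^2$ and attach it. The total added volume is less than $\eps$ if the parameters are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scalar}]
(1) $\Rightarrow$ (2). By Lemma \ref{lower}, $\Or^+$ has positive scalar curvature. So does a finite orientable manifold cover, which exists by Proposition \ref{good}. Such a manifold is a connected sum of spherical space forms and copies of $S^1\times S^2$ \cite{Perelman}, so its fundamental group is virtually free.

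(2) $\Rightarrow$ (3). Let $M//G$ be a summand of $Y$ given by Proposition \ref{good}. The group $\pi_1(M)$ injects into $\pi_1(\Or^+)$, so it is virtually free. Hence $M$ is not aspherical. As it is irreducible, it is a spherical space form, and $M//G$ is spherical by Theorem \ref{quoted}(2). Now use Lemma \ref{X}.

(3) $\Rightarrow$ (1). Spherical and cylindrical orbifolds have positive scalar curvature. A necklace with links $L_1$ and $L_2$ is a lowering of a connected sum, along edges labelled $q$, of the spherical suspensions of $L_1$ and $L_2$. So it has positive scalar curvature by Lemma \ref{lower}. This property is preserved by $0$-surgeries.

For the last statement, let $\nu(\Or)$ be the infimum of the volumes of metrics with $R>-\frac32$. If $\Or$ has no metric of positive scalar curvature then scaling gives $\sigma(\Or)=-\frac32\nu(\Or)^{2/3}$. For a good closed orientable orbifold, $\nu$ is the total volume of the hyperbolic pieces in its geometric decomposition \cite[Section 10]{KL}. Thus $\nu(\Or^+)=\nu(Y)=V$. Lemma \ref{lower} gives $\nu(\Or^+)\le\nu(\Or)$. On the other hand, $\widehat X$ has positive scalar curvature, so it has such metrics of arbitrarily small volume. Since $\Or$ is obtained from $\widehat X\sqcup Y$ by $0$-surgeries, $\nu(\Or)\le\nu(Y)$.
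\end{proof}

\begin{remark}
One cannot replace $\pi_1(\Or^+)$ by $\pi_1(\Or)$ in Theorem \ref{scalar}. Take the hyperbolic orbifold given by the figure-eight knot in $S^3$ with label $4$. Form its connected sum with $S^1\times(E_4\cup E_5)$, of cone type, along the edges labelled $4$. The result has fundamental group $\Z$. But $\Or^+$ is obtained by lowering $5$ to $4$, and it has a hyperbolic summand.
\end{remark}

\appendix
\section{Orbifolds without bad surfaces} \label{appendix}

In this appendix we prove Lemma \ref{irred} and Proposition \ref{good}. Besides the geometrization of orientable $3$-manifolds, we use the following results. All actions are smooth actions of finite groups, and they may reverse orientation.

\begin{theorem} \label{quoted}
\begin{enumerate}
\item A closed orientable $3$-orbifold with no bad surface is finitely covered by a manifold \cite[Corollary 1.3]{BLP}, \cite{KL}; compare \cite[Section 2]{LR}.
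\item An action on a closed geometric $3$-manifold preserves a geometric structure \cite{DL,MS}. An action on a compact $3$-manifold with finite-volume hyperbolic interior preserves a complete hyperbolic metric on the interior \cite{DL}. An action on $D^3$ is conjugate to an orthogonal one \cite[Theorem E and Section 2.4]{DL}.
\item If $G$ acts on a closed orientable $3$-manifold with $\pi_2\ne0$ then there is a homotopically nontrivial embedded sphere whose $G$-translates are pairwise equal or disjoint \cite{Dunwoody,MY}.
\item If $G$ acts on a closed orientable irreducible $3$-manifold that is not geometric then the JSJ tori can be chosen to be $G$-invariant \cite[Theorem 8.6]{MS}.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma \ref{irred}]
A spherical surface in $M//G$ lifts to a union of spheres, each of whose stabilizers preserves its sides. Fix an invariant metric. Let $B$ be a ball bounded by one of the spheres, of at most half the total volume if $M=S^3$. Two distinct translates of $B$ have disjoint boundaries. They are not nested, since they have equal volume. They do not cover $M$, since that would force $M=S^3$ and contradict the choice of $B$. So they are disjoint. The image of $B$ is then its quotient by its stabilizer, which is discal by Theorem \ref{quoted}(2).
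\end{proof}

\subsection{The orientation cover}
The next lemma is proved by cut and paste in the presence of an involution, in the manner of Kim-Tollefson \cite{KT}.

\begin{lemma} \label{cover}
Let $\Or$ be closed, connected and nonorientable. If its orientation cover $\widehat\Or$ contains a bad surface then so does $\Or$.
\end{lemma}
\begin{proof}
Let $N$ be $|\widehat\Or|$ with the preimages of the vertices of $\Or$ removed. Let $K\subset N$ be the singular locus and let $\iota$ be the deck involution. Rescaling the angle in tubes around $K$ makes $N$ a smooth orientable manifold, on which $\iota$ is smooth. The fixed set of $\iota$ is a surface $\Phi$, and each component of the $1$-manifold $K$ lies in $\Phi$ or misses it.

For a set $Z$ meeting $K$ in finitely many points, let $n(Z)$ be their number. Let $\omega(Z)\in\bigoplus_{k\ge2}\Z_2$ record the parity of the number of points with each label. For a disk, we count only interior points. A sphere $F$ transverse to $K$ gives a bad surface exactly when $n(F)\le2$ and $\omega(F)\ne0$. We call such a sphere bad.

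Make a bad sphere $F$ transverse to $\Phi$. Near a circle $c$ of $F\cap\Phi$ there are coordinates $(x,y,z)\in c\times\R^2$ in which $\iota$ changes the sign of $z$, and $K$ consists of lines $\{x=\text{const},\,z=0\}$. Isotope $F$ so that it equals $\{y=z\}$ there. As $\iota$ is free off $\Phi$, a further perturbation makes $F$ transverse to $\iota F$, with the intersection circles outside $\Phi$ missing $K$. Among bad spheres in this position, choose $F$ so that $F\cap\iota F$ has the fewest circles. If there are none, $F$ projects to a bad surface in $\Or$.

Otherwise, among the innermost disks that these circles bound in $\iota F$, let $D$ minimize $n(D)$. The circle $c=\D D$ divides $F$ into disks $D_1$ and $D_2$. Each $D_i$ contains the image under $\iota$ of an innermost disk of $\iota F$, so $n(D)\le n(D_i)$.

Suppose that $\iota c\ne c$. Then $D\cap\iota D=\emptyset$ and $n(c)=0$. Surger $F$ along $D$, using two parallel copies of $D$. The resulting spheres $F_1,F_2$ satisfy $n(F_i)\le n(F)$ and $\omega(F_1)+\omega(F_2)=\omega(F)$, so one of them is bad. The copies of $D$ miss $\iota F$ and the $\iota$-images of these copies. Hence $F_i\cap\iota F_i$ has fewer circles than $F\cap\iota F$, a contradiction.

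Thus $\iota c=c$, and we may assume that $\iota D=D_1$. Near $c$, the spheres $D\cup D_2$ and $\iota(D\cup D_2)$ bound opposite quadrants. Round the corner of $D\cup D_2$ into its quadrant, obtaining a sphere $F_2$. If $c\subset\Phi$, this moves the sphere off $\Phi$ near $c$. In all cases $n(F_2)\le2$, $\omega(F_2)=\omega(F)-\omega(c)$, and $F_2\cap\iota F_2$ has fewer circles than $F\cap\iota F$. Minimality forces $\omega(c)=\omega(F)\ne0$. In particular $c\subset\Phi$.

Now straighten the invariant sphere $D\cup\iota D$ equivariantly to $\{y=0\}$ near $c$. It meets $K$ in $2n(D)+n(c)\le n(F)$ points, with parity $\omega(c)\ne0$. So it is bad. Since $\iota$ preserves its sides, it projects to a bad surface in $\Or$.
\end{proof}

\subsection{Equivariant decomposition}

\begin{proof}[Proof of Proposition \ref{good}]
We may assume that $\Or$ is connected. By Lemma \ref{cover} and Theorem \ref{quoted}(1), $\Or$ has a finite manifold cover. Passing to a regular cover, write $\Or=M//G$ with $M$ closed and orientable.

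Consider finite $G$-invariant families of disjoint spheres in $M$, none bounding a ball, such that the stabilizer of each sphere preserves its sides. By Kneser-Haken finiteness, there is such a family $\mathcal S$ with the largest number of parallelism classes. Cut along $\mathcal S$ and attach balls with orthogonal actions, obtaining a $G$-manifold $M'$. Then $\Or$ is obtained from $M'//G$ by $0$-surgeries.

We claim that the components of $M'$ are irreducible. If not, the Poincar\'e conjecture and Theorem \ref{quoted}(3) give an invariant family of disjoint homotopically nontrivial spheres in $M'$. Replace it by the boundary of a thin invariant tubular neighborhood. The new spheres have side-preserving stabilizers and may be assumed to miss the centers of the attached balls. Push them radially out of these balls. In $M$ they neither bound balls nor are parallel to members of $\mathcal S$, since in either case they would bound balls in $M'$. This contradicts the choice of $\mathcal S$.

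It remains to show that $M//G$ has Thurston type when $M$ is irreducible. It is good, and it is irreducible by Lemma \ref{irred}. If $M$ is geometric, apply Theorem \ref{quoted}(2). Otherwise, take invariant JSJ tori and replace them by the boundary of an invariant tubular neighborhood. Their images in $M//G$ are $\pi_1$-injective Euclidean surfaces.

Let $Z$ be a complementary piece in $M$, with stabilizer $G_Z$. If $Z$ is hyperbolic, Theorem \ref{quoted}(2) applies. If not, $Z$ is Seifert fibered with incompressible boundary, and its double is modelled on $\R^3$ or $H^2\times\R$. By Theorem \ref{quoted}(2), the double has such a structure that is invariant under $G_Z\times\Z_2$. The fixed set $\D Z$ of the reflection is totally geodesic, so the universal cover of $Z$ is a convex subset of the model space. The normal exponential map of its boundary then identifies $(\Int Z)//G_Z$ with a quotient of the whole model space.
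\end{proof}

\end{document}
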